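\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prob}{Problem}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}

\title{Number of Irreducible Polynomials of Given Degree and Genus in Two Variables over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the absolutely irreducible polynomials in two variables over a fixed finite field $\F_q$, up to scalars, by degree $d$ and genus $g$. Put $\delta=\binom{d-1}2-g$. If $\delta\to\infty$ with $\delta\le d^2/100$, their number is asymptotic to $q^{3d+g-1}\prod_{i\ge1}(1-q^{-i})^{-3}$. In the same range, the number of rational points on the normalized affine curve tends to a Poisson variable with mean $q+1+1/(q-1)$. This is the law conjectured by Achter, Erman, Kedlaya, Wood and Zureick-Brown for the family of all curves of genus $g$. Both results follow from an asymptotic formula for irreducible curves of given genus on an arbitrary smooth projective surface. There is no restriction on $q$ or on the types of the singularities.
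\end{abstract}

\section{Introduction}

Fix a finite field $\F_q$ of characteristic $p$. An absolutely irreducible $f\in\F_q[x,y]$ has two basic invariants, its degree and the geometric genus of the curve $f=0$. We study the following questions as the degree grows.

\begin{Prob}\label{Pb1}
How many absolutely irreducible polynomials in $\F_q[x,y]$ have a prescribed degree and a prescribed genus?
\end{Prob}

\begin{Prob}\label{Pb2}
As $f$ runs through these polynomials, how is the number of rational points on the normalization of the curve $f=0$ distributed?
\end{Prob}

If the genus is ignored, Problem~\ref{Pb1} is well understood. Carlitz \cite{Car} showed that almost all polynomials of large total degree are irreducible, and Cohen \cite{Coh} treated the vector degree. Recursions and finer expansions are due to Bodin \cite{Bod}, Hou and Mullen \cite{HM}, and von zur Gathen, Viola and Ziegler \cite{GVZ}. Charles and Poonen \cite{CP} extended Carlitz's theorem to arbitrary varieties.

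Much less is known once the genus is prescribed. The irreducible plane curves of degree $d$ and genus $g$ form a Severi variety. It is irreducible of dimension $3d+g-1$, by Harris \cite{Har} in characteristic $0$ and by Christ, He and Tyomkin \cite{CHT} in general. This settles Problem~\ref{Pb1} for fixed $d$ and $q\to\infty$, but not for fixed $q$. For fixed $q$, put $\delta=\binom{d-1}2-g$. Poonen \cite{Poo} proved that the curves with $\delta=0$ have limiting density $(1-q^{-1})(1-q^{-2})(1-q^{-3})$. With the same sieve, Gunther \cite{Gun} found the density of curves with any fixed number of singular points.

Two difficulties appear when $\delta$ is much larger than $d$. The expected density $q^{-\delta}$ falls far below the error terms of the sieve. Moreover, Carlitz's theorem has no analogue for a single value of $\delta$, since reducible curves are then no longer negligible (see the Remark in Section~\ref{S5}).

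Problem~\ref{Pb2} has been solved for smooth plane curves \cite{BDFL}, where the limit is a finite sum of bounded random variables. For the family $\mathcal M_g$ of all smooth curves of genus $g$, Achter, Erman, Kedlaya, Wood and Zureick-Brown \cite{AEKWZ} conjectured a Poisson limit with mean
\begin{equation}\label{lambda}
q+1+\frac1{q-1}.
\end{equation}
Their heuristic rests on the stable cohomology of $\mathcal M_g$, and it also predicts $\#\mathcal M_g(\F_q)\sim q^{3g-3}\prod_{i\ge1}(1-q^{-i})^{-1}$. They proved a version in which $q$ grows faster than a power of $g$.

Our notation is as follows. Polynomials are counted up to scalars. We write $I(d,g)$ for the number of absolutely irreducible $f$ of total degree $d$ and genus $g$, and $I(m,n;g)$ for the corresponding number with $(\deg_xf,\deg_yf)=(m,n)$. To treat both at once, let $S$ be a smooth projective geometrically connected surface over $\F_q$. Fix a finite morphism $\pi:S\to\PP^2$ and a constant $B$, and let $H=\pi^*\OO(1)$. (Every ample line bundle has a power of this form.) A line bundle $L$ has \emph{size $d$} if
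\[
L-dH\ \text{is nef}\qquad\text{and}\qquad L\cdot H\le Bd .
\]
Let $\mathcal I_S(L,\delta)$ be the set of geometrically integral curves $C\in|L|$ over $\F_q$ whose arithmetic genus exceeds the geometric genus by $\delta$. Let $\mathcal Z_S(T)=\prod_P(1-T^{\deg P})^{-1}$ be the zeta function of $S$. The letter $P$ denotes a closed point, and $Q=q^{\deg P}$. The degree of a finite set of closed points is the sum of their degrees. Implied constants, and the positive constants denoted by $c$, depend only on $S,\pi,B$ and on the set $\Sigma$ of Section~\ref{S3}.

The main result, Theorem~\ref{Tmain}, is a formula for $\#\mathcal I_S(L,\delta)$ that is uniform in $0\le\delta\le d^2/100$. For the plane it gives
\begin{equation}\label{plane}
I(d,g)=q^{3d+g-1}\Bigl(\prod_{i\ge1}(1-q^{-i})^{-3}+O\bigl(q^{-c\sqrt\delta}\bigr)\Bigr).
\end{equation}
Thus Problem~\ref{Pb1} is solved for a positive proportion of all genera, over every finite field. Theorem~\ref{TPoi} solves Problem~\ref{Pb2} in the same range as $\delta\to\infty$. For affine plane curves the limit is Poisson, and its mean is exactly \eqref{lambda}. We also count the points of $\mathcal M_g(\F_q)$ that have a plane model of degree $d$. These form a small part of $\mathcal M_g$, so the conjecture of \cite{AEKWZ} itself remains open, as do both problems for small genus.

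Section~\ref{S2} computes the local densities. Section~\ref{S3} counts the irreducible curves with prescribed singular points. Its key step, Lemma~\ref{Lupper}, shows that these points can impose many dependent conditions only if they lie in special position. In Section~\ref{S4} we show that special positions are rare enough to compensate for this, and we prove the main theorems. Section~\ref{S5} specializes them to polynomials. One combinatorial estimate is postponed to Appendix~\ref{App}.

It remains to recall infinitely near points, on which all the proofs rest. Let $f$ be a nonzero reduced element of $\widehat\OO_P\cong\F_Q[[x,y]]$, of multiplicity $m\ge0$. If $m\le1$, the \emph{cluster} of $f$ is empty. If $m\ge2$, it consists of $P$ with weight $m$, together with the clusters of the strict transform of $f$ at the closed points of the exceptional line over $P$. So it is a finite set of points $\fp$ with weights $m_\fp\ge2$. Intersecting the strict transform with the exceptional line over $\fp$ gives
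\begin{equation}\label{prox}
\sum_{\fp'\text{ directly above }\fp}m_{\fp'}\deg\fp'\le m_\fp\deg\fp .
\end{equation}
A \emph{cluster on $S$} is a family $K=(K_P)$ in which each $K_P$ is the cluster of a germ at $P$ and almost all $K_P$ are empty. Put
\[
M(K)=\sum_{\fp\in K}m_\fp\deg\fp,\qquad \delta(K)=\sum_{\fp\in K}\binom{m_\fp}2\deg\fp ,
\]
and write $M_P=M(K_P)/\deg P$ and $\delta_P=\delta(K_P)/\deg P$. By Max Noether's formula, $\delta_P$ is the codimension over $\F_Q$ of $\widehat\OO_P/(f)$ in its normalization. Hence the cluster of a curve in $\mathcal I_S(L,\delta)$ has $\delta(K)=\delta$. Since $m_\fp\ge2$,
\begin{equation}\label{ineq}
M(K)\le2\delta(K),\qquad\sum_{\fp\in K}m_\fp^2\deg\fp\le4\delta(K),\qquad\delta_P\le M_P^2 .
\end{equation}
Let $\sigma:X\to S$ be the blow-up of all points of $K$. Let $E_\fp$ be the total transform of the exceptional line over $\fp$, and put $E_K=\sum m_\fp E_\fp$. Then
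\begin{equation}\label{RR}
\omega_X=\sigma^*\omega_S\Bigl(\sum E_\fp\Bigr),\qquad\chi(\sigma^*L-E_K)=\chi(L)-\delta(K)-M(K).
\end{equation}
We call $K_P$ \emph{simple} if it consists only of $P$ with weight $2$, as for a node or an ordinary cusp. Let $Z$ be the set of points where $K$ is simple, let $K^*$ be the rest of $K$, and put $M^*=M(K^*)$. Thus $M(K)=M^*+2\deg Z$.

\section{Local densities}\label{S2}

\subsection{A mass formula for plane curve singularities}

Let $\mu_P$ be the Haar probability measure on $\widehat\OO_P$, and let $\mu_P(K_P)$ be the measure of the set of germs with cluster $K_P$. Let $b_{P,j}(f)$ be the number of branches of $f$ whose residue field is $\F_{Q^j}$.

\begin{Lem}\label{Llocal}
Let $f\in\widehat\OO_P$ have cluster $K_P$.
\begin{itemize}
\item[(i)] Every germ congruent to $f$ modulo $\fm_P^{M_P+2}$ is reduced and has the same cluster and the same numbers $b_{P,j}$ as $f$.
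\item[(ii)] $\mu_P(K_P)\le Q^{-\delta_P-M_P}$.
\item[(iii)] The empty cluster has measure $1-Q^{-3}$, and the simple cluster has measure $Q^{-3}+O(Q^{-4})$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) We use induction on $M_P$; the empty cluster is clear. Otherwise the two germs have the same multiplicity $m\ge2$. Their strict transforms are congruent modulo the $(M_P-m+2)$-th power of the equation of the exceptional line. At each closed point of that line, the invariant corresponding to $M_P$ is at most $M_P-m$, so the induction hypothesis applies.

(ii) By (i) we may assume $f\in\OO_{S,P}$. Take $K=K_P$. Over a neighborhood of $P$ we have $\OO_X(-E_K)\cong\OO_X(C')$, where $C'$ is the strict transform of $f=0$. Since $R^1\sigma_*\OO_X=0$ and $C'$ is finite over this neighborhood, $R^1\sigma_*\OO_X(-E_K)=0$. By \eqref{RR} the ideal $\sigma_*\OO_X(-E_K)$ has index $Q^{\delta_P+M_P}$. Its completion contains every germ with cluster $K_P$.

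(iii) The cluster is empty exactly when $f\notin\fm_P^2$. It is simple whenever $f\in\fm_P^2$ and the quadratic part has distinct roots, which happens for a proportion $1-Q^{-1}$ of $\fm_P^2$.
\end{proof}

The next lemma says that complicated clusters are rare, even when $Q=2$. It is proved in Appendix~\ref{App}.

\begin{Lem}\label{Ltree}
The sum of $Q^{-7M_P/8}$ over all clusters $K_P$ that are neither empty nor simple is $O(Q^{-5/2})$.
\end{Lem}

Since $\sum_PQ^{-5/2}$ converges, summing over all clusters $K^*$ on $S$ without simple points gives
\begin{equation}\label{star}
\sum_{K^*}q^{-7M(K^*)/8}<\infty .
\end{equation}

\begin{Thm}\label{Tmass}
Let $\xi_1,\xi_2,\dots\ge0$, with almost all $\xi_j=1$. Then
\[
\int Q^{\delta_P(f)}\prod_j\xi_j^{\,b_{P,j}(f)}\,d\mu_P=\prod_{i\ge2}(1-Q^{-i})^{-1}\cdot\exp\Bigl(\sum_{j\ge1}\frac{\xi_j-1}{j(Q^j-1)}\Bigr).
\]
\end{Thm}

\noindent{\bf Note.} We use Serre's mass formula \cite{Ser}: over a local field with $Q$ residue classes, the sum of $|\disc A|/\#\Aut A$ over the isomorphism classes of separable totally ramified extensions $A$ of degree $e$ is $Q^{1-e}$. The passage to \'etale algebras follows Bhargava \cite{Bha}. The change of variables is the one used over $\mathbb Q_p$ by Shankar and Tsimerman \cite[\S2.3]{ST}; a motivic relative is due to Gorsky \cite{Gor}.

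\begin{proof}[Proof of Theorem~\ref{Tmass}]
Let $\OO=\F_Q[[x]]$, with fraction field $F$. Almost every $f$ is uniquely a unit times a Weierstrass polynomial $w=y^n+c_1y^{n-1}+\dots+c_n$, with $n\ge0$ and $c_i\in x\OO$. Modulo $x^l$, the unit multiples of a given $w$ have measure $(1-Q^{-1})Q^{-nl}$. So $\mu_P$ pushes forward to $1-Q^{-1}$ times the measure on $\bigsqcup_n(x\OO)^n$ obtained by restricting the Haar probability measures of the $\OO^n$.

For almost all $w$ the algebra $A=F[y]/(w)$ is \'etale. Given $A$, send an element $\alpha$ of the radical of the maximal order $\OO_A$ to its characteristic polynomial. Each $w$ with algebra $A$ is attained $\#\Aut A$ times, and $Q^{\delta_P(w)}=[\OO_A:\OO[\alpha]]$. Give $\OO_A$ measure $1$. Factoring the map through the conjugates of $\alpha$ shows that its Jacobian has absolute value
\[
|\disc A|^{1/2}|\disc w|^{1/2}=|\disc A|\,Q^{-\delta_P(w)} .
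\]
The branches of $w$ correspond to the field factors of $A$. If these have residue degrees $j_1,\dots,j_r$, the radical has measure $Q^{-j_1-\dots-j_r}$. So the integral equals
\[
(1-Q^{-1})\sum_A\frac{|\disc A|}{\#\Aut A}\prod_{i=1}^r\xi_{j_i}Q^{-j_i}.
\]
The sum over all \'etale algebras is the exponential of the sum over fields. By Serre's formula over the unramified extension of degree $j$, the fields with residue degree $j$ and ramification index $e$ satisfy $\sum|\disc A|/\#\Aut A=Q^{j(1-e)}/j$. The sum over fields is therefore
\[
\sum_{e,j\ge1}\frac{\xi_jQ^{-ej}}j=\sum_{j\ge1}\frac{\xi_j}{j(Q^j-1)} .
\]
When all $\xi_j=1$, its exponential is $\prod_{e\ge1}(1-Q^{-e})^{-1}$. The theorem follows.
\end{proof}

\subsection{Asymptotic formula for $\kappa_S(\delta)$}

Let $\mu=\prod_P\mu_P$. For a family of germs $f=(f_P)$ put $\delta(f)=\sum_P\delta_P(f_P)\deg P$, and define
\[
\kappa_S(\delta)=q^\delta\mu\{f:\delta(f)=\delta\}=q^\delta\sum_{\delta(K)=\delta}\ \prod_P\mu_P(K_P).
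\]
Since $\#S(\F_{q^j})=q^{2j}+O(q^{3j/2})$, the function $(1-z)\mathcal Z_S(z/q^2)$ is holomorphic and nonzero for $|z|<\sqrt q$. Let $\zeta_S^*>0$ be its value at $z=1$, and put
\[
\kappa_S=\zeta_S^*\prod_{i\ge3}\mathcal Z_S(q^{-i}).
\]

\begin{Thm}\label{Tmodel}
We have $\kappa_S(\delta)=\kappa_S+O(q^{-\sqrt\delta/8})$. Under $\mu$ conditioned on $\delta(f)=\delta$, any finitely many of the $b_{P,j}$ converge as $\delta\to\infty$, in distribution and in all moments, to independent Poisson variables with means $1/(j(Q^j-1))$.
\end{Thm}

\begin{proof}
We have $\sum_\delta\kappa_S(\delta)z^\delta=\prod_P\Phi_P(z)$, where
\[
\Phi_P(z)=\sum_{K_P}\mu_P(K_P)\,Q^{\delta_P}z^{\delta_P\deg P}.
\]
We work in the Banach algebra of power series with norm $\|\sum a_nz^n\|=\sum|a_n|q^{\sqrt n/8}$. By \eqref{ineq}, $\|z^{\delta_P\deg P}\|\le Q^{M_P/8}$. Lemmas~\ref{Llocal} and \ref{Ltree} then give, in norm,
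\[
\Phi_P(z)=1+Q^{-2}z^{\deg P}+O(Q^{-5/2}).
\]
Hence the product in
\[
(1-z)\prod_P\Phi_P(z)=(1-z)\mathcal Z_S(z/q^2)\prod_P(1-Q^{-2}z^{\deg P})\Phi_P(z)
\]
converges in this algebra. The value at $z=1$ is $\kappa_S$, by Theorem~\ref{Tmass}. The sum of the coefficients up to $z^\delta$ is $\kappa_S(\delta)$. This proves the first claim.

Now fix numbers $\xi_{P,j}\ge0$, almost all equal to $1$, and weight each germ by $\prod_j\xi_{P,j}^{\,b_{P,j}}$. Only finitely many $\Phi_P$ change, and by Theorem~\ref{Tmass} their coefficients remain summable. The same argument, with the norm $\sum|a_n|$, shows that the conditional expectation of $\prod\xi_{P,j}^{\,b_{P,j}}$ tends to
\[
\exp\Bigl(\sum_{P,j}\frac{\xi_{P,j}-1}{j(Q^j-1)}\Bigr).
\]
So the joint moment generating functions converge everywhere to that of the stated Poisson variables.
\end{proof}

\section{Number of irreducible curves with a given cluster}\label{S3}

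Throughout this section $d$ is sufficiently large, $L$ has size $d$, and $K$ is a cluster with $\delta=\delta(K)\le d^2/100$. Fix $k$ such that $kH$ is very ample, and embed $S\subset\PP^N$ by $kH$. The \emph{degree} of a divisor $D$ on $S$ means $D\cdot H$. We use Fujita's vanishing theorem \cite{Fuj}, which holds in every characteristic: for each coherent sheaf $\mathcal F$ there is $t_0$ such that $H^i(\mathcal F\otimes L')=0$ whenever $i>0$ and $L'-t_0H$ is nef. In particular $h^0(L)=\chi(L)=O(d^2)$.

Fix a finite set $\Sigma$ of closed points. A \emph{test function} $\theta$ is any function of the numbers $b_{P,j}$ ($P\in\Sigma$, $j\ge1$) with values in $[0,1]$. Put
\[
\nu_\theta(K)=q^{-h^0(L)}\sum_f\theta(f),
\]
where $f$ runs over the sections of $L$ that define a geometrically integral curve with cluster $K$. Let $\mu_\theta(K)$ be the $\mu$-integral of $\theta$ over the families of germs with cluster $K$. By Lemma~\ref{Llocal}(ii),
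\begin{equation}\label{mubound}
\mu_\theta(K)\le q^{-\delta-M(K)}.
\end{equation}

\subsection{Upper bound for an arbitrary cluster}

\begin{Lem}\label{Lcount}
Let $a\ge1$.
\begin{itemize}
\item[(i)] There are at most $q^{a^2/2+O(a)}$ effective divisors of degree at most $a$ on $S$.
\item[(ii)] If $D$ is effective of degree $a$, then $\sum_Rq^{-1.1\deg R}\le q^{O(a)}$, where $R$ runs over the finite sets of closed points of $D$.
\item[(iii)] There are $O(q^{2n})$ sets of closed points of $S$ of degree $n$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) The plane curve $\pi_*D$ has degree at most $a$, so there are $q^{a^2/2+O(a)}$ choices for it. We have $D\le\pi^*\pi_*D$. The latter has at most $aH^2$ components counted with multiplicity, which leaves at most $2^{aH^2}$ choices for $D$.

(ii) A curve of degree $ka$ in $\PP^N$ has at most $ka(q^j+1)$ points over $\F_{q^j}$. So the sum is at most $\mathcal Z_{\PP^1}(q^{-1.1})^{ka}$.

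(iii) The coefficients of $\mathcal Z_S(z/q^2)$ are bounded, since $(1-z)\mathcal Z_S(z/q^2)$ is holomorphic for $|z|<\sqrt q$.
\end{proof}

The next lemma is in the spirit of Max Noether's theorem on the gonality of plane curves; compare \cite{CK}.

\begin{Lem}\label{LNoether}
Let $C\in\mathcal I_S(L,\delta)$, and let $\varphi\in\F_q(C)$ be nonconstant with $\deg\varphi\le d^2/49$. Then $\varphi$ is the restriction of a rational function on $S$ whose polar divisor $D$ satisfies
\[
\deg\varphi\ge0.55\,d\,(D\cdot H).
\]
\end{Lem}

\begin{proof}
Let $\rho:\widetilde C\to C$ be the normalization, let $\Delta$ be the polar divisor of $\varphi$, and put $t=\lfloor d/4\rfloor$. The quotient $\rho_*\OO_{\widetilde C}(\Delta)/\OO_C$ has dimension
\[
\delta+\deg\varphi<\frac{d^2}{32}<\binom{t+2}2
\]
over $\F_q$. So there is a nonzero ternary form of degree $t$ whose pullback $G\in H^0(S,tH)$ satisfies $G\varphi\in H^0(C,tH)$. The section $G$ does not vanish on $C$, because $C\cdot H>tH^2$. By Serre duality and Fujita's theorem, $H^1(S,tH-L)=0$. Hence $G\varphi$ lifts to some $G_1\in H^0(S,tH)$, and $\varphi$ is the restriction of $G_1/G$.

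Let $D$ be the polar divisor of $G_1/G$ and put $a=D\cdot H$. The pencil defined by $G_1/G$ has no fixed component, so $D$ is nef. Since $D\le\operatorname{div}G$, we get $D^2\le ta\le ad/4$. The Hodge index theorem gives $D^2\le a^2$.

Let $n_\fp$ be the multiplicities of the pencil at its base points, including the infinitely near ones. Let $m_\fp$ be the multiplicities of the strict transforms of $C$ at these points. Then
\[
\sum n_\fp^2\deg\fp=D^2,\qquad\deg\varphi=L\cdot D-\sum n_\fp m_\fp\deg\fp .
\]
The points with $m_\fp\le1$ contribute at most $D^2\le ad/4$ to the last sum. The others belong to the cluster of $C$. By \eqref{ineq} and the Cauchy--Schwarz inequality they contribute at most $\sqrt{4\delta D^2}\le ad/5$. Since $L\cdot D\ge ad$, the lemma follows.
\end{proof}

We now measure how special the position of $K$ is. Let $a(K)$ be the largest $a\ge1$ for which some effective divisor $D$ of degree $a$ satisfies
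\begin{equation}\label{special}
M^*+2\deg(Z\cap D)\ge\frac{ad}2 ,
\end{equation}
and let $a(K)=0$ if there is no such $a$. The left side is at most $M(K)\le2\delta$, so
\begin{equation}\label{abound}
a(K)\le d/25 .
\end{equation}

\begin{Lem}\label{Lupper}
With $a=a(K)$, we have $\nu_\theta(K)\le q^{-\delta-M(K)+a^2+O(a+1)}$.
\end{Lem}

\begin{proof}
We may assume that some $C\in\mathcal I_S(L,\delta)$ has cluster $K$. Its strict transform $\widetilde C\subset X$ is its normalization and has class $\sigma^*L-E_K$. Every section of $L$ with cluster $K$ lies in $H^0(X,\OO_X(\widetilde C))$. By \eqref{RR}, the restriction sequence of $\widetilde C$, and duality on $\widetilde C$,
\[
h^0(\OO_X(\widetilde C))\le h^0(L)-\delta-M(K)+h^1(\OO_S)+h^0(\omega_X|_{\widetilde C}).
\]
It remains to show that the last term is at most $a^2+O(a+1)$.

Let $W$ be the positive part of a fixed canonical divisor of $S$. For large $d$, the curve $C$ is not a component of this canonical divisor, and $W\cdot L=O(d)$. Put
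\[
\Delta_K=\Bigl(\sigma^*W+\sum_{\fp\in K}E_\fp\Bigr)\Big|_{\widetilde C}.
\]
Then $h^0(\omega_X|_{\widetilde C})\le h^0(\Delta_K)$, and $\deg\Delta_K=M(K)+O(d)\le d^2/49$.

Let $\varphi$ be a nonconstant function with poles bounded by $\Delta_K$, and take $D$ as in Lemma~\ref{LNoether}. All poles of $\varphi$ lie over $D$. Therefore
\[
0.55\,d\,(D\cdot H)\le\deg\varphi\le M^*+2\deg(Z\cap D)+O(d).
\]
So either $D\cdot H=O(1)$ or $D$ satisfies \eqref{special}. In both cases $D\cdot H\le a+O(1)$. A rational function on $S$ is determined up to a scalar by its divisors of zeros and poles, which have equal degree. By Lemma~\ref{Lcount}(i), the number of functions with poles bounded by $\Delta_K$ is thus at most $q^{a^2+O(a+1)}$. This number is $q^{h^0(\Delta_K)}$.
\end{proof}

\subsection{Asymptotic formula for a good cluster}

Put $s=\lfloor d/(10k)\rfloor$. We call $K$ \emph{good} if
\begin{itemize}
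\item[(G1)] $M^*\le s/3$, and
\item[(G2)] $\deg(Z\cap\pi^{-1}\Gamma)<b^2/2+bd/100$ for every $b\ge1$ and every irreducible plane curve $\Gamma$ of degree $b$ over $\F_q$.
\end{itemize}

\begin{Lem}\label{Lci}
If $K$ is good, there are coprime ternary forms $U,V$, of positive degrees at most $0.154\,d$, that vanish on $\pi(Z)$.
\end{Lem}

\begin{proof}
Let $U$ be a nonzero form of least positive degree $u$ vanishing on $\pi(Z)$. Since $\deg\pi(Z)\le\delta$, we have $u\le\max(1,\sqrt{2\delta})\le d/7$. By minimality, $U$ is a product of distinct irreducible forms $U_i$, say of degrees $b_i$. Put $e=\lceil d/100\rceil$. The forms of degree $e+b_i$ modulo $U_i$ make up a space of dimension $b_ie+b_i(b_i+3)/2$. By (G2), some form $V_i$ of this degree is not divisible by $U_i$ and vanishes at the points of $\pi(Z)$ on $U_i=0$. Then $V=\sum_iV_iU/U_i$ vanishes on $\pi(Z)$, is coprime to $U$, and has degree $u+e\le0.154\,d$.
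\end{proof}

\begin{Lem}\label{Lgood}
If $K$ is good, then $\nu_\theta(K)=\mu_\theta(K)\bigl(1+O(q^{-cd})\bigr)$.
\end{Lem}

\begin{proof}
Take $U,V$ from Lemma~\ref{Lci} and pull them back to $S$. They have finitely many common zeros.

\medskip
{\bf Step 1.} \emph{Every reduced $C\in|L|$ with cluster $K$ is geometrically integral.}

Suppose that $C=C_1+C_2$ over $\overline{\F}_q$, with $C_1,C_2\ne0$ and $C_1\cdot L\le L^2/2$. Put $a=C_1\cdot H$. The Hodge index theorem gives $C_1^2\le(C_1\cdot L)^2/L^2\le C_1\cdot L/2$, so $C_1\cdot C_2\ge ad/2$.

On the other hand, the strict transforms of $C_1$ and $C_2$ on $X$ are disjoint. So $C_1\cdot C_2$ is the sum, over the geometric points of $K$, of the products of their multiplicities. Each geometric point of $Z$ on $C_1$ contributes at most $1$. There are at most $0.154\,ad$ such points, since $U$ and $V$ do not both vanish on a component of $C_1$. All multiplicities of $C_1$ are at most $ka$, so $K^*$ contributes at most $kaM^*\le ad/30$. The total is less than $ad/2$, a contradiction.

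\medskip
{\bf Step 2.} \emph{The local conditions are independent.}

Let $\mathcal J_0=\prod_{P\in Z}\fm_P^4$. It contains $(U,V)^4$, with quotient of finite length. The ideal $(U,V)^4$ has five generators and four relations. These give a resolution by sums of line bundles $-tH$ with $0\le t\le5\cdot0.154\,d=0.77\,d$. By Fujita's theorem,
\begin{equation}\label{van}
H^1(\mathcal J_0\otimes L')=H^2(\mathcal J_0\otimes L')=0\quad\text{whenever }L'-\lceil0.78\,d\rceil H\text{ is nef}.
\end{equation}
As $2sk\le d/5$, Castelnuovo--Mumford regularity shows that $\mathcal J_0\otimes(L-2skH)$ is globally generated.

Call an ideal $\mathcal J'=\prod\fm_P^{n_P}$ \emph{small} if $\sum n_P\deg P\le s$. Then $\mathcal J'(skH)$ is globally generated, and the forms of degree $s$ on $\PP^N$ surject onto $(\OO_S/\mathcal J')(skH)$. Both facts are seen over $\overline{\F}_q$ by taking products of linear forms. Put
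\[
\mathcal J=\prod_{K_P\ne\emptyset\text{ or }P\in\Sigma}\fm_P^{M_P+2}=\mathcal J_0\mathcal J_1 .
\]
By (G1), $\mathcal J_1$ is small. So $\mathcal J_0\otimes(L-skH)$ and $\mathcal J\otimes(L-skH)$ are globally generated.

Let $T$ be the set of closed points outside the zero set of $\mathcal J$, and let $\mathcal J_2$ be a small ideal with zero set in $T$. The three maps
\[
H^0(L)\to L/\mathcal J_0L,\qquad H^0(\mathcal J_0L)\to L/\mathcal J_1L,\qquad H^0(\mathcal JL)\to L/\mathcal J_2L
\]
are surjective. For the first this follows from \eqref{van}. For the other two, multiply the global generators just found by forms of degree $s$.

Thus a uniformly random $f\in H^0(L)$ is uniform modulo $\mathcal J$. By Lemma~\ref{Llocal}(i), its class modulo $\mathcal J$ determines whether $f$ has cluster $K_P$ at every $P\notin T$, and in that case it determines $\theta(f)$. Fix such a class, and let $f$ be uniform in it. Say that $f$ is \emph{singular} at $P$ if it lies in $\fm_P^2L$. By Step 1 it suffices to prove
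\begin{equation}\label{sieve}
\operatorname{Prob}(f\text{ is singular at no }P\in T)=\prod_{P\in T}(1-Q^{-3})+O(q^{-cd}),
\end{equation}
because the product is at least $\mathcal Z_S(q^{-3})^{-1}$.

\medskip
{\bf Step 3.} \emph{Points of degree at most $r=\lfloor s/4\rfloor$.}

Let $T_f$ be the set of points of $T$ of degree at most $r$ at which $f$ is singular. Then
\[
\Bigl|\mathbf 1_{T_f=\emptyset}-\sum_{R\subset T_f,\ \deg R\le r}(-1)^{\#R}\Bigr|\le\#\{R\subset T_f:r<\deg R\le2r\}.
\]
To see this when $T_f\ne\emptyset$, fix a point of $T_f$ and pair the subsets that differ only in that point. By Step 2, if $R\subset T$ and $\deg R\le2r$, then $f$ is singular at all points of $R$ with probability $q^{-3\deg R}$. Taking expectations and using Lemma~\ref{Lcount}(iii), we get
\[
\operatorname{Prob}(T_f=\emptyset)=\prod_{P\in T}(1-Q^{-3})+O(q^{-r}).
\]

\medskip
{\bf Step 4.} \emph{Points of degree greater than $r$.}

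We use Poonen's method of decoupling the derivatives \cite[Lemma 2.6]{Poo}. Cover $S$ by finitely many open sets $S'$ with the following property. Each lies in a standard chart $x_i\ne0$ of $\PP^N$, and two of the affine coordinates, $t_1$ and $t_2$, have differentials forming a basis of $\Omega^1_{S'}$. Let $\partial_1,\partial_2$ be the dual derivations. Let $\eta$ run over a basis of $H^0(\mathcal J\otimes(L-skH))$. The $O(d^2)$ open sets $S''=S'\cap\{\eta\ne0\}$ cover $T$. Fix one of them.

Put $\tau=\lfloor(s-1)/p\rfloor$. We may sample $f$ as
\[
f=f_0+\eta x_i^s\,(g_0^p+t_1g_1^p+t_2g_2^p),
\]
where $f_0$ is uniform in the given class and $g_0,g_1,g_2$ are uniform polynomials of degree at most $\tau$ in the affine coordinates, all independent. Put $h=f/(\eta x_i^s)$ and $h_0=f_0/(\eta x_i^s)$. Then $\partial_jh=\partial_jh_0+g_j^p$ for $j=1,2$. These rational functions have polar divisors of degree $O(d)$ on $S$, and hence zero divisors of degree $O(d)$ when they are nonzero.

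Let $Y\subset S''$ be a closed integral subscheme that has positive dimension or is a point of degree greater than $r$. The restrictions to $Y$ of the polynomials of degree at most $\tau$ form a space of dimension at least $\min(\tau,r)$. Indeed, the dimension increases strictly with $\tau$ until the space is a ring. So a condition that prescribes $g_j^p$ on $Y$ holds with probability at most $\epsilon=q^{-\min(\tau,r)}$.

Choose $f_0,g_1,g_2,g_0$ in this order. Except with probability $\epsilon$, the zero set of $\partial_1h$ in $S''$ is a curve of degree $O(d)$ or is empty. Except with probability $O(d\epsilon)$, the function $\partial_2h$ vanishes identically on none of its components. By B\'ezout's theorem there are then $O(d^2)$ common zeros. Except with probability $O(d^2\epsilon)$, the function $h$ vanishes at none of those of degree greater than $r$.

Summing over $S''$, we find that $f$ is singular at some $P\in T$ of degree greater than $r$ with probability $O(d^4\epsilon)$. Together with Step 3 this proves \eqref{sieve}.
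\end{proof}

\section{Number of irreducible curves of given genus}\label{S4}

\subsection{Asymptotic formula for $\#\mathcal I_S(L,\delta)$}

\begin{Thm}\label{Tmain}
Let $d$ be sufficiently large, let $L$ have size $d$, and let $0\le\delta\le d^2/100$. Then
\begin{equation}\label{main}
\#\mathcal I_S(L,\delta)=\frac{q^{h^0(L)-\delta}}{q-1}\bigl(\kappa_S(\delta)+O(q^{-cd})\bigr)
=\frac{q^{h^0(L)-\delta}}{q-1}\bigl(\kappa_S+O(q^{-c\sqrt\delta})\bigr).
\end{equation}
More generally, uniformly in the test function $\theta$,
\begin{equation}\label{maintheta}
\sum_{C\in\mathcal I_S(L,\delta)}\theta(C)=\frac{q^{h^0(L)-\delta}}{q-1}\Bigl(q^\delta\int_{\delta(f)=\delta}\theta\,d\mu+O(q^{-cd})\Bigr).
\end{equation}
\end{Thm}

\noindent{\bf Note.} The proof weighs the excess dimension of a linear system against the rarity of the special position that causes it. Over $\mathbb C$, a comparison of this kind between dimensions underlies the irreducibility criteria of Greuel, Lossen and Shustin \cite{GLS} for equisingular families.

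\begin{proof}[Proof of Theorem~\ref{Tmain}]
By Theorem~\ref{Tmodel} it suffices to prove \eqref{maintheta}, that is,
\[
q^\delta\sum_{\delta(K)=\delta}\bigl(\nu_\theta(K)-\mu_\theta(K)\bigr)=O(q^{-cd}).
\]
By Lemma~\ref{Lgood}, the good clusters contribute $O(\kappa_S(\delta)q^{-cd})=O(q^{-cd})$. By \eqref{mubound} and Lemma~\ref{Lupper}, it remains to show
\begin{equation}\label{bad}
\sum_{\substack{\delta(K)=\delta\\K\text{ not good}}}q^{-M(K)+a(K)^2+O(a(K)+1)}=O(q^{-cd}).
\end{equation}

Given an effective divisor $D$, split $K$ into $K^*$, $Z_1=Z\cap D$ and $Z_2=Z\setminus D$. Then
\[
M(K)=M^*+2\deg Z_1+2\deg Z_2 .
\]
Once $K^*$ and $Z_1$ are chosen, the condition $\delta(K)=\delta$ fixes $\deg Z_2$. By Lemma~\ref{Lcount}(iii), the sum of $q^{-2\deg Z_2}$ over $Z_2$ is then $O(1)$. We use this in each of three cases.

\medskip
{\bf Case 1.} Assume $a(K)=a\ge1$. For a fixed $D$ of degree $a$, the sum of $q^{-M(K)}$ over the clusters satisfying \eqref{special} is at most
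\[
O(1)\,q^{-ad/16}\sum_{K^*}q^{-7M(K^*)/8}\sum_{Z_1\subset D}q^{-\frac74\deg Z_1}\le q^{-ad/16+O(a)},
\]
by \eqref{star} and Lemma~\ref{Lcount}(ii). There are at most $q^{a^2/2+O(a)}$ choices of $D$. By \eqref{abound},
\[
\frac32a^2-\frac{ad}{16}\le ad\Bigl(\frac3{50}-\frac1{16}\Bigr)=-\frac{ad}{400}.
\]
So this case contributes at most $\sum_{a\ge1}q^{-ad/400+O(a)}=O(q^{-cd})$ to \eqref{bad}.

\medskip
{\bf Case 2.} Assume that $a(K)=0$ and (G1) fails. Taking $D=0$ and using \eqref{star}, we see that the contribution is $O(q^{-s/24})$.

\medskip
{\bf Case 3.} Assume that $a(K)=0$ and (G2) fails for a curve $\Gamma$ of degree $b$. Then $b^2/2\le\delta$, so $b\le d/7$. Take $D=\pi^*\Gamma$, which has degree $O(b)$. Since $\deg Z_1\ge b^2/2+bd/100$, the sum of $q^{-M(K)}$ for a fixed $\Gamma$ is at most
\[
O(1)\,q^{-0.9(b^2/2+bd/100)}\sum_{Z_1\subset D}q^{-1.1\deg Z_1}\le q^{-0.45\,b^2-0.009\,bd+O(b)}.
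\]
There are at most $q^{b^2/2+O(b)}$ choices of $\Gamma$, and $0.05\,b^2\le0.008\,bd$. So the contribution is at most $\sum_{b\ge1}q^{-bd/1000+O(b)}=O(q^{-cd})$. This proves \eqref{bad}.
\end{proof}

\subsection{Distribution of the number of points}

\begin{Thm}\label{TPoi}
Let $C$ be uniformly random in $\mathcal I_S(L,\delta)$, where $L$ has size $d$, and let $\delta\to\infty$ with $\delta\le d^2/100$. Then any finitely many of the numbers $b_{P,j}(C)$ converge, in distribution and in all moments, to independent Poisson variables with means $1/(j(Q^j-1))$.

In particular, for any subset $A\subset S(\F_q)$, the number of rational points of the normalization $\widetilde C$ lying over $A$ converges in the same sense to a Poisson variable with mean $\#A/(q-1)$.
\end{Thm}

\begin{proof}
Let $\Sigma$ contain the points concerned. Apply \eqref{maintheta} to indicator functions and divide by \eqref{main}. Since $\kappa_S(\delta)\to\kappa_S>0$, Theorem~\ref{Tmodel} gives convergence in distribution.

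By \eqref{ineq}, all multiplicities are at most $d$, and hence so are all $b_{P,j}$. Thus a monomial of degree $e$ in the $b_{P,j}$, divided by $d^e$, agrees with a test function on both sides of \eqref{maintheta}. Since $d^eq^{-cd}\to0$, the moments converge as well. The last quantity in the theorem is $\sum_{P\in A}b_{P,1}(C)$.
\end{proof}

\section{Corresponding results for the total degree and the vector degree}\label{S5}

For absolutely irreducible $f\in\F_q[x,y]$, let $N(f)$ be the number of rational points on the normalization of the affine curve $f=0$.

\subsection{Asymptotic formula for $I(d,g)$}

\begin{Thm}\label{Tplane}
Let $\delta=\binom{d-1}2-g$. Formula \eqref{plane} holds uniformly for $0\le\delta\le d^2/100$. Let $\delta\to\infty$ in this range, and let $f$ be uniformly random among the polynomials counted by $I(d,g)$. Then $N(f)$ converges, in distribution and in all moments, to a Poisson variable with mean $q+1+1/(q-1)$.
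\end{Thm}

\begin{proof}
Take $S=\PP^2$, $\pi$ the identity, and $L=\OO(d)$. Then $h^0(L)-\delta=3d+g$. From $\mathcal Z_S(T)^{-1}=(1-T)(1-qT)(1-q^2T)$ we get
\[
\kappa_S=(1-q^{-1})\prod_{i\ge1}(1-q^{-i})^{-3}.
\]
Now apply Theorem~\ref{Tmain}, and apply Theorem~\ref{TPoi} with $A=\F_q^2$. The mean is $q^2/(q-1)$, which equals \eqref{lambda}.
\end{proof}

The same formula counts abstract curves.

\begin{Thm}\label{Tmod}
In the range of Theorem~\ref{Tplane}, let $Y$ run over the isomorphism classes of smooth projective geometrically connected curves of genus $g$ over $\F_q$ that are birational over $\F_q$ to a plane curve of degree $d$. For sufficiently large $d$,
\[
\sum_Y\frac1{\#\Aut Y}=\frac{q^{3d+g-9}}{(1-q^{-2})(1-q^{-3})}\Bigl(\prod_{i\ge1}(1-q^{-i})^{-3}+O\bigl(q^{-c\sqrt\delta}\bigr)\Bigr).
\]
\end{Thm}

\begin{proof}
Consider two birational maps from $Y$ onto plane curves $C$ and $C'$ of degree $d$. Let $u,v$ be the affine coordinates of the second. The functions $u$, $v$ and $u+v$ are nonconstant of degree at most $d$. By Lemma~\ref{LNoether}, each is a ratio of linear forms on $C$, say
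\[
\frac{\ell_1}{\ell_2}+\frac{\ell_3}{\ell_4}=\frac{\ell_5}{\ell_6}.
\]
Since $d>3$, this identity holds on $\PP^2$. Comparing poles shows that $\ell_2$ and $\ell_4$ are proportional. Hence the two maps differ by an element of $\mathrm{PGL}_3(\F_q)$. So each $Y$ has exactly $\#\mathrm{PGL}_3(\F_q)/\#\Aut Y$ plane models of degree $d$, and the sum equals $I(d,g)/\#\mathrm{PGL}_3(\F_q)$.
\end{proof}

\noindent{\bf Remark.}
\begin{itemize}
\item[(i)] Let $d-1\le\delta\le d^2/100$. The union of a line and an irreducible curve of degree $d-1$ and genus $g+1$ also has a cluster with $\delta(K)=\delta$. By Theorem~\ref{Tmain}, the number of such unions has the same order of magnitude as $I(d,g)$.
\item[(ii)] The constant $1/100$ has not been optimized. The method needs the typical set of singular points to be in general position. A double point imposes three conditions, so in the plane a different idea is required beyond $\delta\approx d^2/6$.
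\end{itemize}

\subsection{Asymptotic formula for $I(m,n;g)$}

\begin{Thm}\label{Tvec}
Let $m\le n\le Bm$ and $\delta=(m-1)(n-1)-g$. Uniformly for $0\le\delta\le m^2/100$,
\[
I(m,n;g)=q^{2m+2n+g-1}\Bigl(\prod_{i\ge1}(1-q^{-i})^{-4}+O\bigl(q^{-c\sqrt\delta}\bigr)\Bigr).
\]
As $\delta\to\infty$ in this range, $N(f)$ has the same limit law as in Theorem~\ref{Tplane}.
\end{Thm}

\begin{proof}
Take $S=\PP^1\times\PP^1$ and $\pi=(x_0y_0:x_0y_1+x_1y_0:x_1y_1)$. Then $L=\OO(m,n)$ has size $m$, with $B+1$ in place of $B$, and $h^0(L)-\delta=2m+2n+g$. Here $\mathcal Z_S(T)^{-1}=(1-T)(1-qT)^2(1-q^2T)$, so $\kappa_S=(1-q^{-1})\prod_{i\ge1}(1-q^{-i})^{-4}$. Apply Theorems~\ref{Tmain} and \ref{TPoi}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{Ltree}}\label{App}

We enlarge the set of clusters to a set with a simple recursive description. A \emph{tree} $\mathcal T$ over $\F_Q$ of depth $0$ is empty, and has $m(\mathcal T)=M(\mathcal T)=0$. A tree of depth at most $n+1$ is either empty or consists of the following data:
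\begin{itemize}
\item an integer $m(\mathcal T)\ge2$;
\item for each closed point $x$ of $\PP^1_{\F_Q}$, of degree $j_x$ over $\F_Q$, a tree $\mathcal T_x$ over $\F_{Q^{j_x}}$ of depth at most $n$, subject to $\sum_xj_x\,m(\mathcal T_x)\le m(\mathcal T)$.
\end{itemize}
In the second case put $M(\mathcal T)=m(\mathcal T)+\sum_xj_xM(\mathcal T_x)$. Choose a coordinate on every exceptional line. By \eqref{prox}, each cluster at $P$ then gives a tree with $M(\mathcal T)=M_P$, and distinct clusters give distinct trees.

\begin{proof}[Proof of Lemma~\ref{Ltree}]
Put $\lambda=Q^{-7/8}$. For $0\le w\le1$ let $z=\lambda w$ and
\[
G_{Q,n}(w)=\sum_{\mathcal T\text{ of depth }\le n}w^{m(\mathcal T)}\lambda^{M(\mathcal T)},\qquad\Pi=\prod_xG_{Q^{j_x},n}(z^{j_x}).
\]
Fix the $\mathcal T_x$ and put $l=\sum j_x\,m(\mathcal T_x)$. The sum of $z^{m(\mathcal T)}$ over the allowed values of $m(\mathcal T)$ is $z^2/(1-z)$ if $l=0$, and $z^l/(1-z)$ otherwise. Hence
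\begin{equation}\label{rec}
G_{Q,n+1}(w)=1+\frac{z^2+\Pi-1}{1-z}=\Pi\Bigl(1+\frac{z^2}{1-z}+z(1-\Pi^{-1})\Bigr).
\end{equation}

We claim that $\log G_{Q,n}(w)\le900z^2$ for all $Q$, $n$ and $w$. This is clear for $n=0$. Assume it for $n$. The line has $Q+1$ points of degree $1$ and at most $Q^j/2$ points of degree $j\ge2$. Since $z\le\lambda$,
\begin{equation}\label{Pi}
\log\Pi\le900\sum_x(\lambda z)^{2j_x}\le900\,\gamma_Qz^2,\qquad
\gamma_Q=(Q+1)Q^{-7/4}+\frac{Q^{-13/4}}{2(1-Q^{-5/2})}.
\end{equation}
The number $\gamma_Q$ decreases with $Q$, and $\gamma_2<0.96$. Also $1/(1-z)\le3$, and
\[
1-\Pi^{-1}\le\min(1,\log\Pi)\le\sqrt{\log\Pi}\le30z .
\]
So \eqref{rec} gives $\log G_{Q,n+1}(w)\le(864+3+30)z^2\le900z^2$. This proves the claim.

Finally take $w=1$. By \eqref{Pi}, $\Pi-1=O(\gamma_Q\lambda^2)=O(Q^{-5/2})$, uniformly in $n$. The empty cluster and the simple cluster contribute $1$ and $\lambda^2$ to $G_{Q,n+1}(1)$. By \eqref{rec}, the remaining trees contribute
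\[
\frac{\lambda^3+\Pi-1}{1-\lambda}=O(Q^{-5/2}).
\]
Letting $n\to\infty$ proves the lemma.
\end{proof}

\end{document}
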